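\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sumstar}{\sideset{}{^{*}}\sum}

\begin{document}

\title{Sharp bounds for the moments of $L'(\rho)$ in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(s)$ be the $L$-function of a holomorphic or Maass newform. For every real $k$, we prove an unconditional lower bound of the order predicted by Gonek and Hejhal for the $2k$th moment of $L'(\rho)$ over the simple zeros on the critical line. A matching upper bound holds unconditionally for $0<k\leq 1$ and, for holomorphic forms, for all $k>0$ on the Riemann Hypothesis for $L(s)$. The lower bound comes from an integral inequality that detects simple zeros using only continuous mean squares.
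\end{abstract}

\maketitle

\section{Introduction \& statement of the main results}

Let $f$ be a cuspidal newform of any level and nebentypus, either holomorphic or a Maass form of weight zero. We write $L(s)=\sum\lambda(n)n^{-s}$ for its $L$-function, normalized so that the critical line is $\Re s=\frac12$. There are $N_f(T)\sim\frac{T}{\pi}\log T$ non-trivial zeros $\rho=\beta+i\gamma$ with $0<\gamma\leq T$, and our subject is the size of
\[
J_k(T,f)=\frac{1}{N_f(T)}\sum_{0<\gamma\leq T}\big|L'(\rho)\big|^{2k}.
\]

For the corresponding moments $J_k(T)$ of the Riemann zeta-function, Gonek \cite{Gon89} and Hejhal \cite{Hej89} predicted that
\begin{equation}\label{GH}
J_k(T)\asymp(\log T)^{k(k+2)}.
\end{equation}
On the Riemann Hypothesis, Milinovich \cite{Mil10} proved the upper bound for $k\in\mathbb{N}$ up to a factor $(\log T)^{\varepsilon}$. Kirila \cite{Kir20} removed this factor using the method of Harper \cite{Har13}. Conditional lower bounds of the predicted order were found in \cite{MN14a,Gao21} for positive $k$ and in \cite{HLZ22,GZ22} for negative $k$.

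The same order is expected for $J_k(T,f)$, but much less has been proved. The lower bounds just mentioned start from an asymptotic formula for a sum such as $\sum\zeta'(\rho)A(\rho)$, with $A$ a Dirichlet polynomial. In degree two no such formula is available, even for $A=1$, and it is difficult to show that $L'(\rho)\neq0$ at all. Conrey and Ghosh \cite{CG88} found infinitely many simple zeros for $f=\Delta$, Booker \cite{Boo16} did so for every holomorphic newform, and Booker, Cho, and Kim \cite{BCK19} treated Maass forms. For holomorphic $f$, de Faveri \cite{dF21} obtained $\Omega(T^{c})$ simple zeros for $c<2/27$, and for $c<1/5$ in level one. The closest work to ours is that of Milinovich and Ng \cite{MN14b}. For holomorphic $f$, on the Riemann Hypothesis for $L(s)$, they showed that $J_1(T,f)\asymp(\log T)^3$, that $J_k(T,f)\ll(\log T)^{k(k+2)+\varepsilon}$ for $k\geq\frac12$, and hence that there are $\gg T(\log T)^{-\varepsilon}$ simple zeros.

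We prove the predicted lower bound for every real $k$, with no hypothesis. A star on a sum restricts it to \emph{simple zeros on the critical line}.

\begin{theorem}\label{th1}
There is an absolute constant $\delta>0$ with the following property. Let $k\in\mathbb{R}$. If $T$ is sufficiently large and $T^{1-\delta}\leq H\leq T$, then
\[
\sumstar_{T<\gamma\leq T+H}\big|L'(\rho)\big|^{2k}\gg_{f,k}H(\log T)^{(k+1)^2}.
\]
\end{theorem}

At $k=0$ this says that the starred zeros form a positive proportion of all zeros. For positive $k$ we obtain the exact order of magnitude.

\begin{theorem}\label{th2}
\begin{enumerate}[(i)]
\item If $0<k\leq1$, then unconditionally
\[
\sumstar_{0<\gamma\leq T}\big|L'(\rho)\big|^{2k}\asymp_{f,k}T(\log T)^{(k+1)^2}.
\]
\item If $f$ is holomorphic and $L(s)$ satisfies the Riemann Hypothesis, then $J_k(T,f)\asymp_{f,k}(\log T)^{k(k+2)}$ for every real $k>0$.
\end{enumerate}
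\end{theorem}

Our proof evaluates no sum over zeros. Let $Z(t)$ be the Hardy function of $L(s)$. We show that a real function $g$ of compact support with no simple zeros satisfies
\begin{equation}\label{925}
\Big(\int g'^2\Big)^2\leq\frac{9}{25}\int g^2\int g''^2 .
\end{equation}
The frequencies of $Z(t)$ are spread uniformly over an interval, and for such a function the corresponding ratio is $5/9$. So $Z(t)$ must have simple zeros. To reach the $2k$th moment, we apply a quantitative form of (\ref{925}) on intervals of length $\asymp1/\log T$ and average against a weight that imitates $|L(\frac12+it)|^{2k-2}$. We must then exclude the possibility that a sparse set of large values accounts for the failure of (\ref{925}). The fourth moment of $L(s)$ would do this, but it is not known. However, the failure is caused entirely by the terms $n\leq T^{0.49}$ of the approximate functional equation, and their fourth moment is easy to bound.

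The first step of this argument does not depend on the degree.

\begin{theorem}\label{th3}
Let $L(s)$ be the $L$-function of a unitary cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb{Q}$, with Hardy function $Z(t)$. Suppose that for some $c>0$
\begin{equation}\label{hyp}
\int_0^TZ^{(j)}(t)^2\,dt\sim\frac{c}{2j+1}\Big(\frac d2\log T\Big)^{2j}\,T\log T\qquad(j=0,1,2).
\end{equation}
Then $\sum^*_{0<\gamma\leq T}|L'(\rho)|^2\asymp T(\log T)^4$. In particular, $L(s)$ has infinitely many simple zeros on the critical line.
\end{theorem}

The formulae (\ref{hyp}) are the leading terms predicted by the second moment conjecture of \cite{CFKRS}. We do not prove them for any $d\geq3$. Nor do we obtain an upper bound for negative $k$, or the asymptotic formula for $J_1(T,f)$ conjectured in \cite{MN14b}.

Several ingredients come from earlier work. The idea of combining an integral inequality with moments of $Z(t)$ and its derivatives is due to Hall \cite{Hal99}, who used it to find large gaps between zeros. The identity behind (\ref{925}) is of a type used for positive functions in the theory of thin films; see Bernis \cite{Ber96}. Our weights are those of Harper \cite{Har13} and of Radziwi\l\l\ and Soundararajan \cite{RS15}, which Heap and Soundararajan \cite{HS22} applied to lower bounds for continuous moments.

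\section{An inequality that detects simple zeros}

For a compactly supported $C^2$ function $g$, put $\widehat g(\xi)=\int g(x)e^{-i\xi x}dx$ and
\[
Q(g)=\int\big(|g''|^2-10|g'|^2+9.1|g|^2\big)dx=\frac1{2\pi}\int\Pi(\xi)|\widehat g(\xi)|^2d\xi,
\]
where $\Pi(\xi)=\xi^4-10\xi^2+9.1$. Note that $\Pi\geq-16$ everywhere, and that $\Pi(\xi)>0$ unless $1\leq|\xi|\leq3$. We also set $\omega(u)=1.9(1-u)$, so that
\begin{equation}\label{num}
\int_0^1\Pi(\omega(u))\,du=\frac{1.9^4}{5}-\frac{10\cdot1.9^2}{3}+9.1<-0.32 .
\end{equation}

\begin{lemma}\label{ineq}
Let $g\in C^2(\mathbb{R})$ be real and supported in $[a,b]$, with finitely many zeros in $(a,b)$. If $|g'|\leq M$ at each of these zeros, then $Q(g)\geq-91(b-a)M^2$.
\end{lemma}

\begin{proof}
Let $\tau>M/3$ and $G=|g|+\tau$. The zeros of $g$ cut $[a,b]$ into closed intervals, on each of which $G$ is positive and $C^2$. Expanding both sides verifies that
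\[
\Big(G''-\frac{2G'^2}{3G}+3G\Big)^2=G''^2-10G'^2+9G^2+\Psi',\qquad\Psi=G'\Big(6G-\frac{4G'^2}{9G}\Big).
\]
At an endpoint of one of the intervals we have $G=\tau$ and $|G'|\leq3\tau$, so $\Psi$ has the sign of $G'$. Thus $\Psi\geq0$ at the left endpoint and $\Psi\leq0$ at the right one, and the integral of $\Psi'$ is at most zero. Adding over the intervals gives
\begin{equation}\label{tau}
\int_a^b\big(g''^2-10g'^2+9(|g|+\tau)^2\big)dx\geq0 .
\end{equation}
Now use $9(|g|+\tau)^2\leq9.1g^2+819\tau^2$ and let $\tau\to M/3$.
\end{proof}

If $M=0$, then (\ref{tau}) holds with $\tau=0$ for every dilate of $g$, and optimizing the dilation gives (\ref{925}).

Fix $\psi(x)=c_0\max(0,1-x^2)^3$, with $c_0>0$ chosen so that $\int\psi^2=1$. For $\ell\geq1$ let $\psi_\ell(x)=\ell^{-1/2}\psi(x/\ell)$. Given a Hardy function $Z$ and a parameter $\cL\geq1$, define
\[
z_t(x)=Z\Big(t+\frac{1.9x}{\cL}\Big),\qquad g_t=\psi_\ell z_t .
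\]
Let $m(t)$ be the largest value of $|z_t'|$ at a zero of $z_t$ in $(-\ell,\ell)$, with $m(t)=0$ if there is none. Since $\psi_\ell^2\ll1/\ell$, Lemma \ref{ineq} gives
\begin{equation}\label{Qm}
-Q(g_t)\leq C_0\,m(t)^2
\end{equation}
with $C_0$ absolute. If $m(t)>0$, then $m(t)=1.9|L'(\rho)|/\cL$ for a simple zero $\rho=\frac12+i\gamma$ with $|\gamma-t|<2\ell/\cL$. Hence, for any real $k$ and any bounded interval $I$,
\begin{equation}\label{mzeros}
\int_{\{t\in I:\,m(t)>0\}}m(t)^{2k}dt\ll_{k,\ell}\cL^{-2k-1}\sumstar_{\operatorname{dist}(\gamma,I)<2\ell/\cL}\big|L'(\rho)\big|^{2k}.
\end{equation}

\section{Mean values of some Dirichlet polynomials}

In Sections 3--6, $L(s)$ belongs to a newform $f$ of level $q$. Implied constants may depend on $f$ and $k$ unless they are called absolute.

We use the following standard facts; see \cite[Chapter 5]{IK04}. The Kim--Sarnak bound \cite{Kim03} gives $|\lambda(n)|\leq d(n)n^{7/64}$. Together with the simple pole of the Rankin--Selberg series and Karamata's Tauberian theorem, it implies that
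\begin{equation}\label{mertens}
\sum_{p\leq x}\frac{|\lambda(p)|^2\log p}{p}\sim\log x,\qquad\sum_{p\leq x}\frac{|\lambda(p)|^2}{p}=\log\log x+O(1).
\end{equation}
The approximate functional equation and the mean value theorem give
\begin{equation}\label{crude}
\int_{T/2}^{3T}|L(\sigma+it)|^2dt\ll_\varepsilon T^{1+\varepsilon}\qquad(\sigma\geq\tfrac12).
\end{equation}
The Hardy function is $Z(t)=e^{i\theta(t)}L(\frac12+it)$. Both $\theta$ and $Z$ are real for real $t$, and are holomorphic for $\Re t$ large and $|\Im t|\leq1$. In that region $\theta'(t)=\log(\sqrt q\,t/2\pi)+O(1/|t|)$ and $\theta^{(j)}(t)\ll_j|t|^{1-j}$ for $j\geq2$.

We also need a special case of a theorem of Harcos \cite[Theorem 1]{Har03}.

\begin{lemma}\label{harcos}
Let $a,b$ be coprime positive integers, let $r\neq0$, and let $X,P\geq1$. If $F$ is smooth and supported in $[X/8,8X]^2$, with $F^{(i,j)}\ll_{i,j}(P/X)^{i+j}$, then
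\[
\sum_{am-bn=r}\lambda(m)\overline{\lambda(n)}F(am,bn)\ll_\varepsilon P^{11/10}X^{9/10+\varepsilon}.
\]
\end{lemma}

Fix $0<\delta\leq1/100$ and put
\[
H=T^{1-\delta},\qquad\cL=\theta'(T)=\log T+O(1).
\]
Let $\Phi\geq0$ be smooth and supported in $[\frac14,\frac34]$, with $\int\Phi=1$ and $\Phi\geq1$ on $[\frac13,\frac23]$. Write
\[
\langle F\rangle=\frac1H\int F(t)\,\Phi\Big(\frac{t-T}H\Big)dt .
\]
For a Dirichlet polynomial $A(t)=\sum c_nn^{-1/2-it}$, let $\|A\|^2=\sum|c_n|^2/n$. We call $A$ \emph{short} if its length and $\sum|c_n|n^{-1/2}$ are both at most $T^{\delta/10}$. The letter $\phi$ denotes a smooth complex function supported in $[-1,1+\delta]$, and we set
\[
D_\phi(t)=\sum_n\frac{\lambda(n)}{n^{1/2+it}}\,\phi\Big(\frac{\log n}{\cL}\Big),\qquad S[\phi]=2\,\Re\big(e^{i\theta(t)}D_\phi(t)\big).
\]
Estimates involving $\phi$ are uniform over any family in which each derivative is uniformly bounded.

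\begin{lemma}\label{mvt}
As $T\to\infty$, the following hold uniformly for short $A$.
\begin{enumerate}[(i)]
\item $\langle|A|^2\rangle=\|A\|^2+o(1)$ and $\langle|D_\phi A|^2\rangle=\|D_\phi A\|^2+o(1)$.
\item If $\phi(u)=0$ for $u\geq1-\delta$, then $\langle e^{2i\theta}D_\phi^2|A|^2\rangle=o(1)$.
\item If $\phi(u)=0$ for $u\geq0.49$, then $\langle|D_\phi^2A|^2\rangle=\|D_\phi^2A\|^2+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\langle x^{-it}\rangle=x^{-iT}\widehat\Phi(H\log x)$, and $\widehat\Phi$ decays rapidly. Since $H\geq T^{0.99}$, the off-diagonal terms in the mean square of a polynomial of length $O(T^{0.981})$ are negligible. This proves (iii) and the first formula in (i).

In (ii) each term has phase $2\theta(t)-t\log(mna/b)$, where $m,n\leq e^{(1-\delta)\cL}$ and $a,b\leq T^{\delta/10}$. On the support of the weight, the derivative of this phase exceeds $\delta\cL$. Repeated integration by parts shows that the term is negligible.

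For the second formula in (i), it is enough to prove that
\begin{equation}\label{off}
\sum_{am\neq bn}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}\,\phi\Big(\frac{\log m}\cL\Big)\overline\phi\Big(\frac{\log n}\cL\Big)\Big(\frac{bn}{am}\Big)^{iT}\widehat\Phi\Big(H\log\frac{am}{bn}\Big)\ll T^{-1/30}
\end{equation}
for coprime $a,b\leq T^{\delta/10}$. Use a smooth dyadic partition to localize $am\asymp X$, where $X\ll T^{1+1.1\delta}$. The terms with $|am-bn|>XT^{2\delta-1}$ are negligible. For each remaining value $r$ of $am-bn$, write $bn/am=1-r/am$ and insert a redundant smooth cutoff to $bn\asymp X$. The weight is then $\sqrt{ab}/X$ times a function to which Lemma \ref{harcos} applies with $P=T^{2\delta}$. So each dyadic piece is
\[
\ll XT^{2\delta-1}\cdot T^{\delta/10}X^{-1}\cdot T^{2.2\delta}X^{9/10+\varepsilon}\ll T^{-1/10+6\delta}\leq T^{-1/25},
\]
and (\ref{off}) follows.
\end{proof}

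\section{An approximate formula for $Z(t)$}

Let $\kappa\geq0$ be even, smooth, and supported in $[-\delta,\delta]$, with $\int\kappa=1$. Put $V(u)=\int_{u-1}^\infty\kappa$ for $u\geq0$, and extend $V$ smoothly so that $0\leq V\leq1$ and $V(u)=0$ for $u\leq-1$. Then $V=1$ on $[0,1-\delta]$ and $V=0$ on $[1+\delta,\infty)$. We write $Ve^{i\omega x}$ for the function $u\mapsto V(u)e^{i\omega(u)x}$.

\begin{lemma}\label{afe}
Fix $\ell\geq1$, and define $r_t$ by $z_t(x)=S[Ve^{i\omega x}]+r_t(x)$. Then, uniformly for short $A$,
\[
\Big\langle|A|^2\max_{0\leq j\leq2}\ \max_{|x|\leq\ell}\big|r_t^{(j)}(x)\big|^2\Big\rangle=o(1).
\]
\end{lemma}

\begin{proof}
Let $G(w)=\int\kappa(u)e^{wu\cL}du$. This function is even and entire, $G(0)=1$, and $G(w)\ll_je^{|\Re w|\cL}(1+|w|\cL)^{-j}$. For complex $x$ with $|x|\leq\ell+1$, put $h=1.9x/\cL$ and
\[
I(h)=\frac1{2\pi i}\int_{\mathcal{C}}Z(t+h-iw)\,G(w)\frac{dw}w,
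\]
where $\mathcal{C}$ is the segment $\Re w=5\ell/\cL$, $|\Im w|\leq T^{\delta/2}$. Move the segment to $\Re w=-5\ell/\cL$, replace $w$ by $-w$, and use the reality of $Z$. This gives
\[
Z(t+h)=I(h)+\overline{I(\bar h)}+O(T^{-1}).
\]
For $T\leq t\leq T+H$ and $w\in\mathcal{C}$, we have
\[
e^{i\theta(t+h-iw)}=e^{i\theta(t)}e^{(w+ih)\cL}\big(1+O(|w|T^{-\delta})\big).
\]
In the main term, extend $\mathcal{C}$ to a full line, move it to $\Re w=2$, and expand $L(s)$ as a Dirichlet series. Up to $O(T^{-1})$, the result is
\[
\Sigma(h)=e^{i\theta(t)}\sum_n\frac{\lambda(n)}{n^{1/2+it}}\,e^{ih(\cL-\log n)}\,V\Big(\frac{\log n}\cL\Big).
\]
The error term contributes $O\big(T^{-\delta}\int_{\mathcal{C}}|L(\frac12+it+ih+w)G(w)|\,|dw|\big)$. By Cauchy--Schwarz and (\ref{crude}), its mean square is $\ll T^{-2\delta}T^{1+\varepsilon}/H=T^{-\delta+\varepsilon}$.

Thus $r_t(x)=Z(t+h)-\Sigma(h)-\overline{\Sigma(\bar h)}$ is holomorphic in $x$, and $\langle|r_t(x)|^2\rangle\ll T^{-\delta+\varepsilon}$ on $|x|=\ell+1$. The lemma follows from Cauchy's integral formula and the bound $|A|^2\leq T^{\delta/5}$.
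\end{proof}

\section{A weight that imitates a power of $L(s)$}

Let $B$ be a positive integer and let $0<\eta\leq\delta/(200B)$. Put $y=e^{\eta\cL}$ and $y_j=y^{e^{-j}}$, and let $J$ be the least integer with $y_J<2$. For $1\leq i\leq J$, $0\leq j\leq J$, and real $\alpha$, define
\[
P_i=\sum_{y_i<p\leq y_{i-1}}\frac{\lambda(p)}{p^{1/2+it}},\qquad E_i(z)=\sum_{0\leq n\leq B2^i}\frac{z^n}{n!},\qquad N_{\alpha,j}=\prod_{j<i\leq J}E_i(\alpha P_i).
\]
Also let $\cE_j=\exp\big(\Re\sum_{i>j}P_i\big)$ and $\tau_i=B2^i/(10|k|+20)$. We abbreviate $N_\alpha=N_{\alpha,0}$ and $\cE=\cE_0$. The power series shows that
\begin{equation}\label{taylor}
|E_i(z)-e^z|\leq2^{-B2^i}e^{2|z|}.
\end{equation}
For $|z|\leq B2^i/10$ this gives $|e^{-z}E_i(z)-1|\leq0.7^{2^i}$. Consequently, for $|\alpha|\leq|k|+2$,
\begin{equation}\label{good}
|N_{\alpha,j}|\asymp\cE_j^{\,\alpha}\qquad\text{whenever $|P_i|\leq\tau_i$ for all $i>j$.}
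\end{equation}

A \emph{variant} of $N_{\alpha,j}$ is either $N_{\alpha,j}$ itself or the result of replacing one of its factors $E_i(\alpha P_i)$ by $P_i$ or by $P_iE_i(\alpha P_i)$. Since $\sum_{i\geq1}2^ie^{1-i}<8$, every variant has length at most $y^{9B}$.

It is convenient to replace $p^{-it}$ by independent random variables $X(p)$, uniform on the unit circle, and to extend $X$ completely multiplicatively. Then $\|A\|^2=\mathbb{E}|A|^2$, and we use this norm for all functions of the $X(p)$. Let
\[
L_z(v)=\prod_{p\leq z}\ \sum_{n\geq0}\frac{\lambda(p^n)X(p)^n}{p^{n(1/2+iv)}} .
\]
In the next two lemmas $T$ is large, and implied constants do not depend on $B$, $\eta$, or $j$ unless this is indicated.

\begin{lemma}\label{euler}
Let $r\in\{0,1,2\}$ and $0\leq j<J$, put $z=y_j$, and let $A$ be a variant of $N_{k-r,j}$. If $|v_\nu|\leq v$ and $|\Im v_\nu|\leq1/\log y$ for $1\leq\nu\leq r$, then
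\[
\Big\|A\prod_{\nu\leq r}L_z(v_\nu)\Big\|^2\ll(\log z)^{k^2}(2+v\log z)^{O(1)}.
\]
Moreover, $\|N_{k-1}L_y(0)\|^2\asymp(\log y)^{k^2}$.
\end{lemma}

\begin{proof}
Put $\alpha=k-r$, and let $F_i$ be the part of $\prod_\nu L_z(v_\nu)$ coming from $y_i<p\leq y_{i-1}$. Expand each local factor in powers of $X(p)$. Since $7/64<1/8$, we find that
\begin{equation}\label{local}
\|e^{\alpha P_i}F_i\|^2=\prod_{y_i<p\leq y_{i-1}}\Big(1+\frac{|\lambda(p)|^2}p\Big|\alpha+\sum_{\nu\leq r}p^{-iv_\nu}\Big|^2+O(p^{-3/2})\Big).
\end{equation}
By (\ref{mertens}), the sum of $|\lambda(p)|^2/p$ over one block is $O(1)$. Hence (\ref{local}) is $O(1)$, and the same calculation gives $\mathbb{E}|F_i|^4\ll1$. The real and imaginary parts of $P_i$ are sub-Gaussian with bounded variance, so $\mathbb{E}e^{c|P_i|}\ll_c1$.

It follows from (\ref{taylor}) and Cauchy--Schwarz that $\|E_i(\alpha P_i)F_i\|$ and $\|e^{\alpha P_i}F_i\|$ differ by $O(2^{-i})$. Both are at least $1$, because both functions have mean $1$. Also $\|P_iF_i\|$ and $\|P_iE_i(\alpha P_i)F_i\|$ are $O(1)$. The blocks are independent, so
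\[
\Big\|A\prod_{\nu\leq r}L_z(v_\nu)\Big\|^2\ll\exp\Big(\sum_{p\leq z}\frac{|\lambda(p)|^2}p\Big|\alpha+\sum_{\nu\leq r}p^{-iv_\nu}\Big|^2\Big),
\]
and the two sides have the same order when $A=N_{\alpha,j}$. Finally,
\[
\Big|\alpha+\sum_{\nu\leq r}p^{-iv_\nu}\Big|^2=k^2+O\big(\min(1,v\log p)\big),
\]
so by (\ref{mertens}) the exponent is $k^2\log\log z+O(\log(2+v\log z))$.
\end{proof}

The case $r=0$, with any fixed $\alpha$ in place of $k$, shows that variants of $N_{\alpha,j}$ have norm $\cL^{O(1)}$. By Cauchy--Schwarz, they are short.

We write $o_\eta(1)$ for a quantity whose absolute value has $\lim_{\eta\to0}\limsup_{T\to\infty}$ equal to zero, all other parameters being fixed. With $\gamma_0$ denoting Euler's constant, put
\begin{equation}\label{K}
K=e^{-\gamma_0}\eta^{-1}\|N_{k-1}L_y(0)\|^2\asymp\eta^{-1}(\eta\cL)^{k^2}.
\end{equation}

\begin{lemma}\label{diag}
\begin{enumerate}[(i)]
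\item If $0\leq j<J$ and $A$ is a variant of $N_{k-1,j}$, then $\|D_\phi A\|^2\ll e^jK$.
\item $\|D_\phi^2N_{k-2}\|^2\ll_\eta K$.
\item $\|D_\phi N_{k-1}\|^2=K\big(\int_0^\infty|\phi(u)|^2du+o_\eta(1)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\phi(u)=\int\widetilde\phi(v)e^{-iuv}dv$, where $\widetilde\phi$ decays rapidly. Let $z=y_j$, and let $b$ run over the positive integers with no prime factor up to $z$. Factor each $n$ as $b$ times a $z$-smooth number. Since $A$ involves only primes up to $z$, different $b$ give orthogonal terms, and so
\begin{equation}\label{rough}
\|D_\phi A\|^2=\sum_{b\leq e^{2\cL}}\frac{|\lambda(b)|^2}b\,\Big\|\int\widetilde\phi(v)\,b^{-iv/\cL}A\,L_z(v/\cL)\,dv\Big\|^2 .
\end{equation}
By Minkowski's inequality and Lemma \ref{euler}, each squared norm on the right is $\ll(\log y)^{k^2}$. By (\ref{mertens}), the sum of $|\lambda(b)|^2/b$ is $\ll\cL/\log z=e^j/\eta$. This proves (i).

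For (ii), write $D_\phi=\int\widetilde\phi(v)L_Y(v/\cL)dv$ with $Y=e^{2\cL}$. In $\|N_{k-2}L_Y(v_1)L_Y(v_2)\|^2$ with $v_1,v_2$ real, the primes in $(y,Y]$ contribute an independent factor which is $O(\eta^{-4})$, as in (\ref{local}). Now apply Minkowski's inequality and Lemma \ref{euler} with $r=2$.

For (iii), Cauchy's estimate and Lemma \ref{euler} show that, for real $v$,
\[
\big\|N_{k-1}\big(L_y(v/\cL)-L_y(0)\big)\big\|\ll\eta\,(2+|v|)^{O(1)}\|N_{k-1}L_y(0)\| .
\]
So, when $A=N_{k-1}$ and $z=y$, the norm on the right of (\ref{rough}) equals
\[
\big(|\phi(\cL^{-1}\log b)|+O(\eta)\big)\|N_{k-1}L_y(0)\|.
\]
Let $\mu$ be the measure with mass $e^{\gamma_0}\eta|\lambda(b)|^2/b$ at each point $\cL^{-1}\log b$, with no restriction on the size of $b$. Then $\|D_\phi N_{k-1}\|^2=K\big(\int|\phi|^2d\mu+O(\eta)\big)$. For fixed $s>0$, (\ref{mertens}) and partial summation give
\[
\int e^{-su}d\mu(u)=e^{\gamma_0}\eta\prod_{p>y}\Big(1+\frac{|\lambda(p)|^2}{p^{1+s/\cL}}+O(p^{-3/2})\Big)\longrightarrow e^{\gamma_0}\eta\exp\Big(\int_\eta^\infty e^{-su}\frac{du}u\Big)
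\]
as $T\to\infty$. The last expression tends to $1/s$ as $\eta\to0$. By the continuity theorem for Laplace transforms, $\mu$ tends vaguely to Lebesgue measure on $[0,\infty)$ in this iterated limit. This proves (iii). The convergence is uniform in $\phi$ because our families are equicontinuous and have a common compact support.
\end{proof}

\section{The proof of Theorem \ref{th1}}

It is enough to treat $H=T^{1-\delta}$, since a longer interval contains proportionally many disjoint intervals of this type. We choose the parameters in the following order: $\delta$ and $\ell$, then $B$, then $\eta$, and then a large number $R$. Finally we let $T\to\infty$. Define
\[
\cM[F]=\frac1{2K}\big\langle F\,|N_{k-1}|^2\big\rangle .
\]
Since $S[\phi]^2=2|D_\phi|^2+2\Re(e^{2i\theta}D_\phi^2)$, Lemmas \ref{mvt} and \ref{diag}(iii) give
\begin{align}
\cM\big[S[\phi]^2\big]&\leq2\int_0^\infty|\phi|^2+o_\eta(1)&&\text{in general,}\label{M1}\\
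\cM\big[S[\phi]^2\big]&=\int_0^\infty|\phi|^2+o_\eta(1)&&\text{if $\phi(u)=0$ for $u\geq1-\delta$.}\label{M2}
\end{align}

We first show that $Q(g_t)$ is negative on average. Write $V=V_1+V_2+V_3$ with $V_i\geq0$ smooth and supported in
\[
[-1,\,0.49],\qquad[0.48,\,1-\delta],\qquad[1-2\delta,\,1+\delta],
\]
respectively. Suppressing $t$, write $g=g_t$, and put
\[
g_i(x)=\psi_\ell(x)S[V_ie^{i\omega x}]\quad(i=1,2),\qquad g_3=g-g_1-g_2 .
\]
Let $\|g\|_*^2=\int(g^2+g'^2+g''^2)$. Differentiating in $x$ gives
\begin{equation}\label{deriv}
g_i^{(j)}(x)=S\big[V_i\,\partial_x^j(\psi_\ell(x)e^{i\omega x})\big]\qquad(i=1,2;\ 0\leq j\leq2).
\end{equation}
The same formula holds for $i=3$, apart from the remainder controlled by Lemma \ref{afe}. Applying (\ref{M1}) and integrating over $x$, we obtain
\begin{equation}\label{sizes}
\cM\big[\|g_1\|_*^2+\|g_2\|_*^2\big]\ll1+o_\eta(1),\qquad\cM\big[\|g_3\|_*^2\big]\ll\delta+o_\eta(1).
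\end{equation}
The implied constants in (\ref{sizes})--(\ref{leak}) are absolute. Similarly, (\ref{M2}) gives
\[
\cM[Q(g_1+g_2)]=\int_0^\infty\big(V_1(u)+V_2(u)\big)^2\,Q\big(\psi_\ell(x)e^{i\omega(u)x}\big)\,du+o_\eta(1).
\]
Here $Q(\psi_\ell e^{i\omega x})=\Pi(\omega)+O(1/\ell)$, and $V_1+V_2=1$ on $[0,1-2\delta]$. By (\ref{num}), (\ref{sizes}), and Cauchy--Schwarz,
\begin{equation}\label{neg}
\cM[Q(g)]\leq-0.32+O\big(\sqrt\delta+1/\ell\big)+o_\eta(1).
\end{equation}

Next we show that $g_1$ is responsible for the negative sign. Let $g_0=g_2+g_3$ and
\[
W=\frac{16}{2\pi}\int_{1\leq|\xi|\leq3}|\widehat{g_0}(\xi)|^2d\xi ,
\]
so that $Q(g_0)\geq-W$. On the support of $V_2$ we have $0\leq\omega\leq0.988$. For $|\xi|\geq1$, an integration by parts therefore gives $\int\psi_\ell(x)e^{i(\omega\pm\xi)x}dx\ll\ell^{-1/2}$ there. So the real and imaginary parts of $\widehat{g_2}(\xi)$ have the form $S[\phi]$ with $\phi\ll\ell^{-1/2}$. Using (\ref{M1}) for $g_2$, and Plancherel's theorem and (\ref{sizes}) for $g_3$, we get
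\begin{equation}\label{leak}
\cM[W]\ll\delta+1/\ell+o_\eta(1).
\end{equation}

Put $U=\max(0,-Q(g)-W)$. By (\ref{neg}) and (\ref{leak}), we can fix absolute constants $\delta$ and $\ell$ so that
\begin{equation}\label{U}
\cM[U]\geq0.3
\end{equation}
whenever $\eta$ is small enough in terms of $B$, and $T$ is large. We have two upper bounds for $U$. First, $U\leq C_0m^2$ by (\ref{Qm}). Second,
\[
U\leq|Q(g_0+g_1)-Q(g_0)|\ll\|g_1\|_*\big(\|g_1\|_*+\|g_0\|_*\big).
\]
By Cauchy--Schwarz and (\ref{sizes}), the second bound shows that
\begin{equation}\label{CS}
\cM[U\ind_\cB]\ll\cM\big[\|g_1\|_*^2\ind_\cB\big]^{1/2}
\end{equation}
for every measurable set $\cB$.

Let $\cG$ be the set of $t$ with $|P_i|\leq\tau_i$ for all $i$. We now discard three sets:
\[
\cB_1=\mathbb{R}\setminus\cG,\qquad\cB_2=\{t\in\cG:m>R\,\cE\},\qquad\cB_3=\{t\in\cG:m<\cE/R\}.
\]
Each $P_iN_{k-1}$ is a variant of $N_{k-1}$. So (\ref{deriv}) and Lemmas \ref{mvt}(i) and \ref{diag}(i) give
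\[
\cM\big[\|g_1\|_*^2\ind_{\cB_1}\big]\leq\sum_i\tau_i^{-2}\cM\big[\|g_1\|_*^2|P_i|^2\big]\ll B^{-2},
\]
with a constant independent of $B$ and $\eta$. By (\ref{CS}), we can fix $B$ so that $\cM[U\ind_{\cB_1}]\leq0.05$. We then fix $\eta$ so that (\ref{U}) and (\ref{CS}) hold. From here on constants may depend on $B$ and $\eta$, and so $K\asymp\cL^{k^2}$.

On $\cB_2$, (\ref{good}) gives $|N_{k-1}|\ll\cE|N_{k-2}|\leq R^{-1}m|N_{k-2}|$. Hence
\[
\big\langle\|g_1\|_*^2|N_{k-1}|^2\ind_{\cB_2}\big\rangle\ll R^{-1}\big\langle\|g_1\|_*^4|N_{k-2}|^2\big\rangle^{1/2}\big\langle m^2|N_{k-1}|^2\big\rangle^{1/2}.
\]
We have $\|g_1\|_*^4\ll\int(g_1^4+g_1'^4+g_1''^4)$, and $V_1(u)=0$ for $u\geq0.49$. So the first mean value on the right is $O(K)$ by (\ref{deriv}) and Lemmas \ref{mvt}(iii) and \ref{diag}(ii). Since $m^2\ll\int_{-\ell}^\ell(z_t'^2+z_t''^2)$, the second is $O(K)$ by Lemma \ref{afe} and (\ref{M1}). It follows from (\ref{CS}) that $\cM[U\ind_{\cB_2}]\ll R^{-1/2}$.

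On $\cB_3$, (\ref{good}) gives $U|N_{k-1}|^2\ll m^2\cE^{2k-2}\ll R^{-2}|N_k|^2$. Lemmas \ref{mvt}(i) and \ref{euler} then show that $\cM[U\ind_{\cB_3}]\ll R^{-2}$.

Fix $R$ so large that $\cB_2$ and $\cB_3$ each contribute at most $0.05$ to (\ref{U}). The set that remains contributes at least $0.15$. On it we have $m\asymp\cE$, so $m>0$ and
\[
U|N_{k-1}|^2\ll m^2\cE^{2k-2}\ll m^{2k},
\]
whatever the sign of $k$. Therefore, with $I=[T+\frac14H,\,T+\frac34H]$,
\[
\int_{\{t\in I:\,m(t)>0\}}m(t)^{2k}dt\gg HK\gg H\cL^{k^2}.
\]
Theorem \ref{th1} now follows from (\ref{mzeros}).\qed

\section{The proof of Theorem \ref{th2}}

We begin by passing from continuous moments to discrete ones. The following lemma takes the place of the Cauchy integral argument in \cite{Mil10}, and it applies to every $k>0$.

\begin{lemma}\label{discrete}
Let $L(s)$ be the $L$-function of a unitary cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb{Q}$, and let $k>0$. For large $T$,
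\[
\sumstar_{T<\gamma\leq2T}\big|L'(\rho)\big|^{2k}\ll(\log T)^{2k+1}\Big(T+\int_{T/2}^{3T}\big|L(\tfrac12+it)\big|^{2k}dt\Big).
\]
\end{lemma}

\begin{proof}
Let $F\not\equiv0$ be holomorphic on $|z|\leq8$, with zeros $z_1,\dots,z_n$ in $|z|\leq1$, and let $M=\max_{|z|=7}|F|$. The maximum principle gives $|F(z)|\leq6^{-n}M\prod|z-z_i|$ for $|z|\leq7$, and so $|F'(z_i)|\leq3^{-n}M$. Since $n3^{-2kn}\ll_k1$ and $|F|^{2k}$ is subharmonic,
\[
\sum_i|F'(z_i)|^{2k}\ll_kM^{2k}\ll\iint_{|z|\leq8}|F|^{2k}.
\]
Apply this to $F(z)=L\big(\frac12+(i\nu+z)/\log T\big)$ and sum over the integers $\nu\in[T\log T,2T\log T]$. The sum in the lemma is then seen to be
\[
\ll(\log T)^{2k+1}\max_{|\sigma-\frac12|\leq8/\log T}\int_{T-1}^{2T+1}|L(\sigma+it)|^{2k}dt .
\]
By the functional equation, we may take $\sigma\geq\frac12$. Gabriel's convexity theorem \cite{Gab27} states that, if $F$ is holomorphic and decays rapidly in a vertical strip, then $\int|F(\sigma+it)|^{2k}dt$ is log-convex in $\sigma$. In particular it is at most the sum of its values on the two edges. Apply this to $F(s)=L(s)e^{(s-i\tau)^2}$ on $\frac12\leq\sigma\leq2$, and integrate over $T-2\leq\tau\leq2T+2$. This gives the lemma. (If $d=1$ and $L$ has a pole $s_0$, first multiply $F$ by $(s-s_0)/(s-s_0+1)$.)
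\end{proof}

The next bound follows the method of Heap, Radziwi\l\l, and Soundararajan \cite{HRS19}; see \cite{Hag26} for related results. We include the proof because the required mean values are already at hand.

\begin{lemma}\label{cont}
If $L(s)$ belongs to a newform $f$ and $0<k\leq1$, then
\[
\int_T^{2T}\big|L(\tfrac12+it)\big|^{2k}dt\ll T(\log T)^{k^2}.
\]
\end{lemma}

\begin{proof}
Fix any admissible $\delta$, $B$, and $\eta$. For a given $t$, let $j$ be the largest index with $|P_j|>\tau_j$, and let $j=0$ if there is none. Since $0<k\leq1$, we have $|Z|^{2k}\leq Z^2\cE_j^{2k-2}+\cE_j^{2k}$. By (\ref{good}), it follows that for every $t$
\[
|Z|^{2k}\ll Z^2|N_{k-1}|^2+|N_k|^2+\sum_{j=1}^J4^{-j}\big(Z^2|P_jN_{k-1,j}|^2+|P_jN_{k,j}|^2\big).
\]
Now $P_jN_{\alpha,j}$ is a variant of $N_{\alpha,j-1}$. Lemmas \ref{afe}, \ref{mvt}(i), \ref{euler}, and \ref{diag}(i) therefore give
\[
\langle|Z|^{2k}\rangle\ll\cL^{k^2}\sum_{j\geq0}(e/4)^j\ll\cL^{k^2}.
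\]
This bounds the mean over $[T+\frac13H,\,T+\frac23H]$. Covering $[T,2T]$ by intervals of this type completes the proof.
\end{proof}

\noindent\textit{Proof of Theorem \ref{th2}.} The lower bounds are contained in Theorem \ref{th1}. The upper bound in (i) follows from Lemmas \ref{discrete} and \ref{cont} on summing dyadically.

For (ii), we use a theorem of Hagen \cite[Theorem 2]{Hag24}: a cuspidal automorphic $L$-function that satisfies the Riemann Hypothesis and the Ramanujan conjecture obeys $\int_1^T|L(\frac12+it)|^{2k}dt\ll T(\log T)^{k^2}$ for every $k>0$. The Ramanujan conjecture holds for holomorphic newforms, by the work of Deligne and of Deligne and Serre. Under the hypothesis of (ii) every zero is on the critical line, and multiple zeros contribute nothing to $J_k(T,f)$. So Lemma \ref{discrete} gives the upper bound.\qed

\section{The proof of Theorem \ref{th3}}

The upper bound follows from Lemma \ref{discrete} and the case $j=0$ of (\ref{hyp}). For the lower bound, use the notation of Section 2 with $\cL=\frac d2\log T$. By (\ref{hyp}), for fixed $\ell$ and uniformly for $|x|\leq\ell$,
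\[
\int_T^{2T}z_t^{(j)}(x)^2dt\sim\frac{1.9^{2j}}{2j+1}\,cT\log T\qquad(j=0,1,2).
\]
The product rule gives
\[
Q(g_t)=\int\psi_\ell^2\big(z_t''^2-10z_t'^2+9.1z_t^2\big)dx+O\Big(\ell^{-2}\int_{-\ell}^\ell\big(z_t^2+z_t'^2+z_t''^2\big)dx\Big).
\]
Integrating over $t$ and using (\ref{num}), we find that
\[
\int_T^{2T}Q(g_t)\,dt\leq\big(-0.32+O(1/\ell)+o(1)\big)\,cT\log T .
\]
For a sufficiently large fixed $\ell$, (\ref{Qm}) now yields $\int_T^{2T}m(t)^2dt\gg T\log T$. The theorem follows from (\ref{mzeros}) with $k=1$.\qed

\end{document}
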